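\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\OO{{\mathcal O}}
\newcommand\EE{{\mathcal E}}
\newcommand\LL{{\mathcal L}}
\newcommand\Fr{{\mathcal A}}
\newcommand\Rot{{\mathcal R}}
\newcommand\Ter{{\mathcal T}}
\newcommand\mom{{\mathfrak m}}
\newcommand\jp{\langle\phi\rangle}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Blow-up set for the wave map equation]
{Solutions blowing up on any given compact set for the energy supercritical wave map equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from $\R^{1+N}$, $N\ge 6$, into a compact Riemannian manifold. We construct one smooth metric on a torus, arbitrarily close to the flat metric, for which every nonempty compact set $K\subset\R^N$ is the exact blow-up set, at the first singular time, of a smooth wave map with compactly supported data. Since $K$ can be a ball, partial regularity fails in these dimensions for general compact targets.

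The solutions are branching cascades of focusing free waves. At each focus, a small perturbation of the metric converts part of the incoming wave into waves of much higher frequency, aimed at the next foci. This perturbation is found by solving exactly the local balance of energy and momentum.
\end{abstract}
\maketitle

\section{Introduction}
We consider wave maps $u$ from the Minkowski space $\R^{1+N}$ into a compact Riemannian manifold with metric $g$. In local coordinates, they solve the semilinear system
\begin{equation}\label{wm}
\partial^\mu\big(g_{ij}(u)\partial_\mu u^j\big)=\tfrac12\,\partial_i g_{jk}(u)\,\partial^\mu u^j\partial_\mu u^k .
\end{equation}
Smooth Cauchy data which are constant outside a ball generate a unique maximal smooth solution (see \cite{SS}), and the energy
\[
E(u(t),\partial_tu(t))=\frac12\int\big\{|\partial_tu|_g^2+|\nabla u|_g^2\big\}\,dx
\]
is conserved. For $N\ge3$ the energy is supercritical, and singularities can form in finite time \cite{Sh,CST}.

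Cazenave, Martel and Zhao \cite{CMZ} proved that every compact set is a blow-up set for the focusing energy subcritical equation $\partial_{tt}u-\Delta u=|u|^{p-1}u$. Their solutions follow the ODE $h''=h^p$, and their unbounded kinetic energy is paid for by a negative potential energy. Wave maps have neither ODE blowup nor negative energy. A self-similar singularity at scale $r$ costs an energy $r^{N-2}$, which suggests that the blow-up set has dimension at most $N-2$. For the harmonic map heat flow this is a theorem, valid for every compact target \cite{St,Ch}. We show that for wave maps the blow-up set is nevertheless arbitrary.

\begin{thm}\label{TH:1}
Let $N\ge6$. There is an integer $m$ such that every neighborhood of the flat metric of $\T^m$ in the $\mathcal C^\infty$ topology contains a metric $g$ with the following property. For every nonempty compact set $K\subset\R^N$, there are $T>0$ and a solution $u\in\mathcal C^\infty([-T,0)\times\R^N;\T^m)$ of \eqref{wm}, constant for $|x|$ large, whose blow-up set at time $0$ is $K$. More precisely:
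\begin{itemize}
\item If $x_0\in K$, then for all $r>0$,
\begin{equation}\label{xK}
\limsup_{t\uparrow0}\|\nabla u(t)\|_{L^\infty(|x-x_0|<r)}=\infty .
\end{equation}
\item If $x_0\notin K$, then $u$ extends smoothly to $[-T,0]\times\{|x-x_0|<r\}$ for some $r>0$.
\end{itemize}
\end{thm}

\begin{rem}\label{rk:1}
The metric does not depend on $K$, and $K$ may have nonempty interior. The proof also shows that \eqref{xK} remains true after multiplication by any power of $|t|$, and that $(u,\partial_tu)$ converges strongly in $H^1\times L^2$ as $t\uparrow0$. Thus the blowup is much faster than self-similar, although no energy concentrates.
\end{rem}

Our solution is a free wave outside countably many tiny regions, called events, which accumulate at $\{0\}\times K$. In its own Lorentz frame and at unit scale, an event is the focus of an incoming wave of large amplitude $A$, which winds many times around the torus. A perturbation of the metric of size about $M^2/A^2$ makes this wave radiate a shell of thickness $1/M$ and amplitude at most one, along a light cone whose vertex is at distance $R$. The shell can reach the amplitude $(M/R)^{(N-1)/2}$ at the vertex, where the next event takes place.

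Let $R=M^\theta$, and let $M^c$ be the next value of $M$. The process can be repeated if $1<c<\frac{N-1}2(1-\theta)$. If moreover $\theta(1+c)>1$, the distance between consecutive events on a null line \emph{increases}, although the events shrink. These conditions are compatible exactly when $N>5$. The cascade can then cross macroscopic distances with negligible energy, and we let it follow the tree of dyadic cubes which meet $K$.

The main difficulty is to obtain a smooth metric on a compact manifold. The metric can hardly depend on the components of $u$ which wind, and it cannot have features of size $1/M$. We keep the perturbation independent of the winding components, and we make the shell visible at unit scale by stretching a bounded component logarithmically across it. The resulting balance of momentum is solved exactly in Section~\ref{sec:2}. The cascade is built in Section~\ref{sec:3}, and the metric is assembled in Section~\ref{sec:4}.

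For focusing equations, blow-up sets and surfaces are also prescribed in \cite{Ki,KV,CMZ2,KL}, always through ODE blowup. For supercritical wave maps, self-similar blowup is studied in \cite{Sh,CST,DG,DM,We} and type II blowup in \cite{GIN}. Blowup for defocusing wave equations is obtained in \cite{Tao1,SWZ,CIP}. To our knowledge, no wave map was known to blow up on a set of positive measure at its first singular time.

Several ideas used below come from other works. Tao built a nonlinearity around a solution, subject to the conservation of the stress-energy tensor, in \cite{Tao1}. In \cite{Tao2}, he used a cascade of focusing waves to obtain blowup for a system with bounded nonlinearity in dimension $N\ge11$. Branching cascades go back to Scheffer \cite{Sc}, and Simon \cite{Si} adapted an ambient metric to prescribe the singular set of a minimal hypersurface. Lemma~\ref{le:alg} uses Nash's device of maps with independent first and second derivatives \cite{Na}, and the use of the Nullstellensatz in Lemma~\ref{le:div} follows Smith \cite{Sm}.

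\begin{rem}
The target is built for the purpose, and its dimension is large. The theorem says nothing about round spheres, and the dimensions $N=3,4,5$ are left open.
\end{rem}

\subsection*{Notation}
We write $z=(t,x)$, $x=(x_1,y)$ and $z^\pm=t\pm x_1$. Greek indices are raised with $\eta=-dt^2+|dx|^2$, and $\Box=\partial^\mu\partial_\mu=-4\partial_+\partial_-+\Delta_y$. A free wave is a smooth solution of $\Box u=0$. The retarded solution of $\Box v=f$ is the one supported in the causal future of the support of $f$. Norms of vectors and matrices are Euclidean, and $H^k$ norms are taken in space-time. The cut-off $\chi:\R\to[0,1]$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Since \eqref{wm} is unchanged when $g$ is multiplied by a constant, we may work on $(\R/2\pi L\mathbb Z)^m$ with $L$ large. We identify maps with their lifts to $\R^m$. If $g$ is the flat metric plus a tensor $\gamma$, then \eqref{wm} reads $\Box u=\EE_\gamma(u)$, where
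\begin{equation}\label{def:E}
\EE_\gamma(u)_i=\tfrac12\,\partial_i\gamma_{jk}(u)\,\partial^\mu u^j\partial_\mu u^k-\partial^\mu\big(\gamma_{ij}(u)\partial_\mu u^j\big).
\end{equation}
This expression is linear in $\gamma$. Constants never depend on the parameters $M$, $R$, $M_0$ introduced below, on the event, or on $K$, unless we say so.

\section{The blow-up ansatz}\label{sec:2}
\subsection{Preliminary}
Let $\mathcal W$ be the real vector space of the free waves
\[
W(z)=\operatorname{Re}\int e^{i(-\lambda z^-+p\cdot y-|p|^2z^+/(4\lambda))}\,\widehat W(\lambda,p)\,d\lambda\,dp,
\]
where $\widehat W$ is smooth with compact support in $\{1<\lambda<2,\ |p|<1\}$. Their Cauchy data are Schwartz functions, so that $|W(z)|\le C(1+|z|)^{-1}$. Let $\mathcal P$ be the space of polynomial free waves of degree at most $2$. Let $\Pi=(\Pi^1,\dots,\Pi^{m_0})$ be a basis of $\{P\in\mathcal P:P(0)=0\}$ with $\Pi^1=x_1$, and set $\Xi=(z^-,z^+,y)$.

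\begin{lem}\label{le:dense}
On any ball, every element of $\mathcal P$ is a $\mathcal C^2$ limit of elements of $\mathcal W$.
\end{lem}
\begin{proof}
By the Hahn--Banach theorem, it suffices to show that a real compactly supported distribution which annihilates $\mathcal W$ also annihilates $\mathcal P$. Its Fourier transform is entire and vanishes on an open subset of one half of the light cone, hence on all of this half. So the distribution annihilates $e^{i\lambda n\cdot z}$ for all $\lambda>0$ and all $n$ in this half. Expanding at $\lambda=0$, we see that it annihilates $1$, $n\cdot z$ and $(n\cdot z)^2$. These functions span $\mathcal P$, because a quadratic form which vanishes on the cone is a multiple of the Minkowski form.
\end{proof}

Let $r_1=40N$. We fix $W^*\in\mathcal W$, and then $r_2\ge r_1$, such that
\begin{equation}\label{Wstar}
|W^*-1|\le\tfrac18\ \text{ for }|z|\le r_1,\qquad |W^*|\le\tfrac18\ \text{ for }|z|\ge r_2 .
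\end{equation}
Set $r_3=3Nr_2$ and $L=100r_3$. A constant $\epsilon_0>0$, depending only on $N$, will be fixed in Proposition~\ref{pr:step}. Applying Lemma~\ref{le:dense} to a basis of $\mathcal P$, we find a linear map $P\mapsto W_P$ from $\mathcal P$ to $\mathcal W$ such that, for all rotations $\Rot$ of $\R^N$,
\begin{equation}\label{WP}
\|W_{P\circ\Rot^{-1}}\circ\Rot-P\|_{\mathcal C^2(|z|\le r_3)}\le\epsilon_0/2\quad\text{for }P=\Pi\text{ and }P=\Xi .
\end{equation}
Here the map acts componentwise. All the profiles used below belong to a fixed bounded subset of a finite-dimensional subspace of $\mathcal W$.

\subsection{Focusing waves}
In the rest of this section, $M$ is large and
\begin{equation}\label{param}
A=M^{25/24},\qquad M^{1/20}\le R\le M^{4/9},\qquad F=M/R .
\end{equation}
In the coordinates $(z^-,z^+,y)$, define
\[
\LL(z^-,z^+,y)=\big(Mz^-,\ MR^{-2}(z^+-2R),\ Fy\big).
\]
This affine map multiplies $\eta$ by $F^2$ and sends the point $(t,x_1,y)=(R,R,0)$ to the origin. We use coordinates $\xi=(\xi^0,\dots,\xi^N)=(\phi,\tau,\zeta)$ adapted to the backward cone $\{\phi=0\}$ of this point:
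\[
a=1-\frac{z^+}{2R},\qquad \phi=z^-+\frac{|y|^2}{2Ra},\qquad\tau=\frac{z^+}a,\qquad\zeta=\frac ya .
\]
As $R\to\infty$, we have $a\to1$ and $\xi\to\Xi$ in $\mathcal C^\infty_{\rm loc}$. A direct computation gives
\begin{equation}\label{conf}
\eta=a^2\big(-d\phi\,d\tau+|d\zeta|^2\big),\qquad
\Box=a^{-2}(-4\partial_\phi\partial_\tau+\Delta_\zeta)+\frac{N-1}{Ra}\partial_\phi .
\end{equation}
Let $\Omega_0=\{|\xi|_\infty\le30\}$ and $\Omega=\{|\xi|_\infty<2r_2\}$. For $M$ large,
\[
\Omega_0\subset\{|z|\le r_1\}\subset\{|z|\le r_2\}\subset\Omega\subset\{|z|\le r_3\}.
\]

Fix a smooth function $\chi_1(\tau,\zeta)$ with values in $[0,1]$, equal to $1$ for $|(\tau,\zeta)|_\infty\le23$ and to $0$ for $|(\tau,\zeta)|_\infty\ge29$. Set
\[
\Lambda=M^{\chi_1(\tau,\zeta)},\qquad\jp=(\phi^2+\Lambda^{-2})^{1/2}\ge M^{-1}.
\]
Given a weight $h>0$, we write $f\in\OO(h)$ if, for all $l$ and $\beta$,
\[
|\partial_\phi^l\partial_{\tau,\zeta}^\beta f|\le C_{l,\beta}(\log M)^{C_{l,\beta}}\,h\,\jp^{-l}\quad\text{on }\Omega .
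\]
We have $\OO(h)\OO(h')\subset\OO(hh')$. Functions with uniformly bounded derivatives belong to $\OO(1)$. Moreover $\jp^{\pm1}\in\OO(\jp^{\pm1})$ and $\arsinh(\Lambda\phi)\in\OO(1)$. If $f\in\OO(h)$, then $\partial f\in\OO(h\jp^{-1})$. Since \eqref{conf} contains no $\partial_\phi^2$, we also have $\Box f\in\OO(h\jp^{-1})$.

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$.

\begin{lem}\label{le:beam}
Let $W\in\mathcal W$, $0\le A'\le M^{25/18}$ and $w=A'\,W\circ\LL$. Let
\[
S=\chi(|x|/10)\,\Box(\chi_0(t)w),
\]
and let $b$ be the retarded solution of $\Box b=S$. Then $S$ is supported in $\{|\xi|_\infty\le22\}$, $S\in\OO(\jp^{-1})$, and $b\in\OO(1)$ on $\{|\xi|_\infty<23\}$. Moreover, for all $\beta$,
\begin{equation}\label{err}
\|\partial^\beta(b-\chi_0w)\|_{L^\infty(\R^{1+N})}\le C_\beta M^{-1}.
\end{equation}
\end{lem}
\begin{proof}
The phase in the integral which defines $W\circ\LL$ is
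\[
\Phi=-\lambda Mz^-+Fp\cdot y+\frac{Fa}{2\lambda}|p|^2=-\lambda M\phi+\frac{Fa}{2\lambda}|p+\lambda\zeta|^2 .
\]
On $\Omega$, the integral in $p$ equals
\[
c_N\Big(\frac{\lambda}{Fa}\Big)^{\frac{N-1}2}e^{-i\lambda M\phi}\big(e^{\frac{i\lambda}{2Fa}\Delta_p}\widehat W\big)(\lambda,-\lambda\zeta).
\]
The last factor is compactly supported in $\lambda$, and its derivatives in $(\lambda,\tau,\zeta)$ are uniformly bounded. Hence $F^{(N-1)/2}W\circ\LL$ is a Schwartz function of $M\phi$ depending smoothly on $(\tau,\zeta)$, with uniform bounds. Since $N\ge6$,
\[
F^{\frac{N-1}2}\ge M^{\frac59\cdot\frac52}=M^{\frac{25}{18}}\ge A'.
\]
Therefore $w\in\OO(1)$ on the set where $\Lambda=M$. This gives the assertions on $S$.

Now let $|t|\le1$ and $|x|\ge10$, so that $|a|\le1+|x|/R$. If $|x_1|\ge|x|/2$, then
\[
|\partial_\lambda\Phi|\ge M|z^-|-F|a|\ge F|x| .
\]
Otherwise $|y|\ge|x|/2$, and $|\nabla_p\Phi|\ge F(|y|-|a|)\ge F|x|/4$. The derivatives of $\Phi$ in $(\lambda,p)$ of order at least two are $O(F|x|)$. Integrating by parts and using $F\ge M^{5/9}$, we find that $w$ and its derivatives are $O((M|x|)^{-k})$ in this region, for all $k$. So all the $H^k$ norms of $\Box(b-\chi_0w)$ are $O(M^{-1})$, and this function is supported in $\{|t|\le1\}$. The energy inequality and Sobolev's embedding (recall that $N\ge3$) give \eqref{err}, and the bound on $b$ follows.
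\end{proof}

\subsection{The balance of momentum}
For $\sigma\in\mathbb C^{N+1}$, let $\mathcal D(\sigma)$ be the map $H\mapsto(\sigma^\mu H_{\mu\nu})_\nu$, acting on complex symmetric tensors which are trace-free for the constant metric $-d\phi\,d\tau+|d\zeta|^2$. If $\sigma\ne0$, this map is onto. Indeed, if $v$ annihilates its range, then the symmetric product of $\sigma$ and $v$ is a multiple of the metric. It has rank at most two, so it vanishes, and $v=0$.

The maximal minors of $\mathcal D(\sigma)$ thus have no common zero except the origin. By the Nullstellensatz, the ideal which they generate contains $\sigma_0^d,\dots,\sigma_N^d$ for some $d$. Cramer's rule then gives real polynomial matrices $P_i(\sigma)$, homogeneous of degree $d-1$, with
\begin{equation}\label{null}
\mathcal D(\sigma)P_i(\sigma)=\sigma_i^d\,\mathrm{Id},\qquad0\le i\le N .
\end{equation}
For a one-form $\omega=\sum\omega_id\xi^i$ supported in $\Omega_0$, let $\mom(\omega)$ be the vector of the moments
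\[
\int a^{N+1}\omega_i\,\xi^\beta\,d\xi,\qquad0\le i\le N,\quad\beta\in\{0,\dots,d-1\}^{N+1}.
\]

\begin{lem}\label{le:div}
Let $\omega\in\OO(M\jp^{-1})$ be supported in $\Omega_0$, with $\mom(\omega)=0$. There is a symmetric trace-free tensor $H\in\OO(M)$, supported in $\Omega_0$, such that $\partial^\mu H_{\mu\nu}=-\omega_\nu$.
\end{lem}
\begin{proof}
Choose $\vartheta_0,\dots,\vartheta_{d-1}\in\mathcal C_c^\infty(-1,1)$ with $\int s^k\vartheta_l(s)\,ds=\delta_{kl}$ for $k,l<d$, and set
\[
\pi_if=\sum_{l<d}\vartheta_l(\xi^i)\int(\xi^i)^lf\,d\xi^i .
\]
If $f$ is supported in $\Omega_0$, then $(1-\pi_i)f$ is the $d$-th derivative in $\xi^i$ of a function supported in $\Omega_0$. For $f=a^{N+1}\omega$ we have $\pi_N\cdots\pi_0f=0$, and so
\[
f=\sum_{i=0}^N(1-\pi_i)\pi_{i-1}\cdots\pi_0f=\sum_{i=0}^N\partial_{\xi^i}^df_i .
\]
Note that $\int_{-30}^{30}\jp^{-1}d\phi\le C\log M$. Hence integration in $\phi$ maps $\OO(M\jp^{-1})$ into $\OO(M)$, and each derivative of $\pi_0f$ is bounded by $CM(\log M)^C$. It follows that the derivatives of order $d-1$ of the $f_i$ belong to $\OO(M)$.

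By \eqref{null}, the trace-free tensor $H'=\sum P_i(\partial_\xi)f_i$ has divergence $f$ for the constant metric. The divergence of trace-free symmetric tensors is conformally covariant: by \eqref{conf}, the $\eta$-divergence of $a^{1-N}H'$ is $a^{-N-1}f$. We take $H=-a^{1-N}H'$.
\end{proof}

For a function $U$ with values in $\R^{m_0}$ and a symmetric matrix function $G$, define the one-form
\[
G[U]_\mu=\tfrac12(\partial_\mu G)\,\partial^\nu U\cdot\partial_\nu U .
\]

\begin{lem}\label{le:alg}
\emph{(i)} Let $U$ be a free wave on $\Omega$. Assume that the derivatives of $U/A$ of positive order are uniformly bounded, and that those of order $1$ and $2$ are close enough to those of $\Pi$. For $H$ as in Lemma~\ref{le:div}, there is a symmetric matrix $G\in\OO(M^2/A^2)$, supported in $\Omega_0$, such that
\[
\partial^\mu(G\partial_\mu U)=0,\qquad G[U]_\mu=-\partial^\nu H_{\nu\mu}.
\]
\emph{(ii)} For any smooth one-form $\alpha$, there is a symmetric matrix $G_\alpha$ with $G_\alpha[\Pi]=\alpha$. Its value at $z$ is a linear function of $\alpha(z)$, with fixed smooth coefficients.
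\end{lem}
\begin{proof}
An element of $\mathcal P$ is determined, up to a constant, by its gradient and its trace-free Hessian at any point, and these are arbitrary. Hence, at each point of $\Omega_0$, the map
\[
\Psi\mapsto(\Psi\cdot\partial_\mu U,\ \Psi\cdot\partial_\mu\partial_\nu U)
\]
is an isomorphism from $\R^{m_0}$ onto the pairs made of a covector and a symmetric trace-free tensor. Its inverse belongs to $\OO(1/A)$. In particular, there are vectors $D^\mu\in\OO(1/A)$ with $D^\mu\cdot\partial_\nu U=\delta^\mu_\nu$.

Suppose that $J_\mu$ are vectors such that $H_{\mu\nu}=J_\mu\cdot\partial_\nu U$ is symmetric and trace-free. The matrix
\[
G=J_\mu\otimes D^\mu+D^\mu\otimes J_\mu-H_{\mu\nu}D^\mu\otimes D^\nu
\]
is symmetric and satisfies $G\partial_\nu U=J_\nu$. Therefore
\begin{equation}\label{GU}
G[U]_\mu=\tfrac12\partial_\mu(J^\nu\cdot\partial_\nu U)-J^\nu\cdot\partial_\nu\partial_\mu U=-J^\nu\cdot\partial_\nu\partial_\mu U .
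\end{equation}

Proof of (i). Define $\Psi^{\mu\rho}=-\Psi^{\rho\mu}\in\OO(M/A)$ by $\Psi^{\mu\rho}\cdot\partial_\nu U=0$ and
\[
\Psi^{\mu\rho}\cdot\partial_\sigma\partial_\nu U=-\frac{H^\mu_\sigma\delta^\rho_\nu+H^\mu_\nu\delta^\rho_\sigma-H^\rho_\sigma\delta^\mu_\nu-H^\rho_\nu\delta^\mu_\sigma}{N+1}.
\]
The right-hand side is symmetric and trace-free in $(\sigma,\nu)$, and its contraction in $(\rho,\sigma)$ is $-H^\mu_\nu$. Let $J^\mu=\partial_\rho\Psi^{\mu\rho}\in\OO(M^2/A)$. Then $\partial_\mu J^\mu=0$ and
\[
J^\mu\cdot\partial_\nu U=-\Psi^{\mu\rho}\cdot\partial_\rho\partial_\nu U=H^\mu_\nu .
\]
The above matrix $G$ belongs to $\OO(M^2/A^2)$, and \eqref{GU} gives $G[U]_\mu=-\partial_\nu(J^\nu\cdot\partial_\mu U)=-\partial^\nu H_{\nu\mu}$.

Proof of (ii). Take $U=\Pi$, and define $J^\nu$ by $J^\nu\cdot\partial_\mu\Pi=0$ and
\[
J^\nu\cdot\partial_\rho\partial_\mu\Pi=-\frac{\delta^\nu_\rho\alpha_\mu+\delta^\nu_\mu\alpha_\rho-\frac2{N+1}\eta_{\rho\mu}\alpha^\nu}{N+2-\frac2{N+1}} .
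\]
The conclusion follows from \eqref{GU}, with $H=0$.
\end{proof}

\subsection{One step of the cascade}
We consider four groups of unknowns: $X\in\R^{N+1}$, $U,V\in\R^{m_0}$, and an output $B$ with a bounded number of components. Let $S$ and $b$ be vectors of the same size as $B$, whose components are given by Lemma~\ref{le:beam}. The incoming fields are free waves $X_0,U,V_0,B_0$ on $\Omega$ such that
\begin{gather}
|\partial^\beta(X_0-\Xi)|,\ |\partial^\beta(U/A-\Pi)|,\ |\partial^\beta(V_0/A-\Pi)|\le\epsilon_0\quad\text{for }|\beta|=1,2,\label{H1}\\
|\partial^\beta X_0|,\ |\partial^\beta U|/A,\ |\partial^\beta V_0|/A,\ |\partial^\beta B_0|\le\Gamma_{|\beta|}\quad\text{for }|\beta|\ge1.\label{H2}
\end{gather}

\begin{prop}\label{pr:step}
There is $\epsilon_0>0$ such that, for any sequence $(\Gamma_k)$, the following holds if $M$ is large enough. Assume \eqref{H1}--\eqref{H2}. There are a smooth function $f=(f_X,0,f_V,S)$, supported in $\Omega_0$, and a smooth symmetric tensor $\gamma$ on the torus of the variables $(X,U,V,B)$, with the following properties. Let $u$ be the sum of $(X_0,U,V_0,B_0)$ and of the retarded solution with source $f$.

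\emph{(i)} $\EE_\gamma(u)=f$ on $\Omega$, and $\gamma$ vanishes near $u(z)$ for all $z\in\Omega\setminus\Omega_0$.

\emph{(ii)} $|f|\le M^2$, and $\|\gamma\|_{\mathcal C^k}\le C_kM^{-1/13}$ for all $k$.

\emph{(iii)} $\|f\|_{H^k}\le C_k'\big(M^{k+2}+\|\partial V_0\|_{H^k(\Omega_0)}\big)$ for all $k$.

\noindent The constants $C_k'$ do not depend on the sequence $(\Gamma_k)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Stretching of $X$. Let
\[
\Theta=\frac{\epsilon_0}{\log M}\,\chi(\phi)\big(\arsinh(\Lambda\phi)-\arsinh\phi\big),\qquad X=X_0+(\Theta,0,\dots,0).
\]
The function $\Theta\in\OO(1)$ is supported in $\Omega_0$. We set $f_X=\Box X\in\OO(\jp^{-1})$. We claim that $X$ is a diffeomorphism of $\Omega$ onto its image, and that
\begin{equation}\label{transp}
\frac\partial{\partial X^l}\in\OO(1)\,\jp\partial_\phi+\OO(1)\,\partial_\tau+\OO(1)\cdot\nabla_\zeta .
\end{equation}
Indeed, $|\arsinh(\Lambda\phi)-\arsinh\phi|\le\log M$ and $|\nabla\log\Lambda|\le C\log M$. Hence $\Theta$ and $\partial_{\tau,\zeta}\Theta$ are $O(\epsilon_0)$, and $1+\partial_\phi\Theta=\kappa+O(\epsilon_0)$, where
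\[
\kappa=1+\frac{\epsilon_0}{\log M}\,\chi(\phi)\big(\jp^{-1}-(1+\phi^2)^{-1/2}\big)\ge1 .
\]
By \eqref{H1},
\[
\partial X/\partial\xi=(\mathrm{Id}+O(\epsilon_0))\diag(\kappa,1,\dots,1).
\]
The average of this matrix along a segment of the box $\Omega$ has the same form. It is therefore invertible, and $X$ is injective. Next, $\jp\kappa\ge\epsilon_0/\log M$. So the matrix $(\partial X/\partial\xi)\diag(\jp,1,\dots,1)\in\OO(1)$ has determinant at least $\epsilon_0/(2\log M)$. Its inverse belongs to $\OO(1)$, which proves \eqref{transp}.

The diameter of $X(\Omega)$ is less than $L$, so that $X$ is also injective as a map into the torus. For a function $G$ on $\Omega$, we write $\widetilde G=G\circ X^{-1}$. If $G$ is supported in $\Omega_0$, we extend $\widetilde G$ by zero to the torus. By \eqref{transp}, if $G\in\OO(h)$ on an open set, with $h$ constant, then each derivative of $\widetilde G$ is bounded by $Ch(\log M)^C$ on the image of this set.

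Let $B=B_0+b$ and
\[
\omega_\mu=\Box X\cdot\partial_\mu X+S\cdot\partial_\mu B .
\]
By Lemma~\ref{le:beam}, $\omega$ is supported in $\Omega_0$ and $\omega\in\OO(\jp^{-2})\subset\OO(M\jp^{-1})$. In particular, $|\mom(\omega)|\le CM(\log M)^C$.

\textbf{Step 2.} Adjustment of the moments. Let $\vartheta=\prod_i\chi(\xi^i)$. Consider the one-forms $q=\sum q_i(\xi)d\xi^i$, where the $q_i$ are polynomials of degree less than $d$ in each variable. On this finite-dimensional space, the map $\mom_0:q\mapsto\mom(\vartheta q)$ is given by a Gram matrix, and it has a uniformly bounded inverse.

For $|q|\le M^2$, let $G_V=A^{-2}G_{\vartheta q}$, with the notation of Lemma~\ref{le:alg}(ii). Let $V=V_0+v$, where $v$ is the retarded solution of the linear equation
\[
\Box v=f_V:=-(\mathrm{Id}+G_V)^{-1}(\partial^\mu G_V)\,\partial_\mu(V_0+v).
\]
Since $\Box V_0=0$, this means that
\begin{equation}\label{eqV}
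\partial^\mu\big((\mathrm{Id}+G_V)\partial_\mu V\big)=0\quad\text{on }\Omega .
\end{equation}
Each derivative of $G_V$ is $O(|q|A^{-2})$, and $|q|A^{-2}\le M^{-1/12}$. The energy inequality and Gronwall's lemma give
\begin{equation}\label{estv}
\|\partial v\|_{H^k(\Omega)}+\|f_V\|_{H^k}\le C_k'|q|A^{-2}\|\partial V_0\|_{H^k(\Omega_0)},
\end{equation}
with constants independent of $(\Gamma_k)$. By \eqref{H2} and Sobolev's embedding, each derivative of $v/A$ of positive order is $O(M^{-1/12})$ on $\Omega$. Together with \eqref{H1}, this yields
\[
|G_V[V]-\vartheta q|\le C\epsilon_0|q|
\]
for $M$ large, where $C$ depends only on $N$. We fix $\epsilon_0$ so small that
\[
|q-\mom_0^{-1}\mom(G_V[V])|\le|q|/2,
\]
and that Step 1 and Lemma~\ref{le:alg}(i) apply. Then the continuous map
\[
q\mapsto q-\mom_0^{-1}\mom\big(G_V[V]-\omega\big)
\]
sends the closed ball of radius $2|\mom_0^{-1}\mom(\omega)|\le M^2$ into itself. Brouwer's theorem gives $q$ such that $\mom(\omega-G_V[V])=0$. For this $q$, we have $G_V\in\OO(M/A^2)$ and $G_V[V]\in\OO(M)$.

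Applying Lemma~\ref{le:div} to $\omega-G_V[V]$, and then Lemma~\ref{le:alg}(i), we obtain $G_U\in\OO(M^2/A^2)$, supported in $\Omega_0$, with
\begin{equation}\label{bal}
\partial^\mu\big((\mathrm{Id}+G_U)\partial_\mu U\big)=0,\qquad G_U[U]+G_V[V]=\omega .
\end{equation}

\textbf{Step 3.} Conclusion. By \eqref{H1}, the function $\rho=\partial^\mu U^1\partial_\mu U^1$ equals $A^2(1+O(\epsilon_0))$. Let $\Sigma=S/\rho\in\OO(M/A^2)$. Denoting the coordinates of the torus by $(X,U,V,B)$ as well, we define
\begin{gather*}
\psi=\sum_i\widetilde\Sigma^i(X)\,L\sin\frac{B^i-\widetilde B^i(X)}L,\\
\gamma=\widetilde G_U(X)\,dU\cdot dU+\widetilde G_V(X)\,dV\cdot dV+2\psi\,(dU^1)^2 .
\end{gather*}
By Lemma~\ref{le:beam} and Step 1, the derivatives of $\widetilde B$ of positive order are bounded by powers of $\log M$ on the support of $\widetilde\Sigma$. Since $M^2/A^2=M^{-1/12}$, we obtain the bound on $\gamma$ in (ii). The bound on $f$ in (ii), and (iii), follow from \eqref{estv} and $f_X,S\in\OO(\jp^{-1})$. The tensor $\gamma$ is supported in $\{X\in X(\Omega_0)\}$, which gives the second part of (i).

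It remains to check that $u$ satisfies \eqref{wm} on $\Omega$. Along $u$, we have
\[
\psi=0,\qquad\partial_B\psi=\Sigma,\qquad\partial_X\psi=-\Sigma\cdot\partial_X\widetilde B .
\]
Since $\gamma$ does not depend on $U$ and $V$, the equations for these unknowns are \eqref{eqV} and the first identity of \eqref{bal}. The equation for $B$ is $\Box B=\rho\,\partial_B\psi=S$, which holds. The equation for $X$ is
\[
\Box X^l=\tfrac12(\partial_l\widetilde G_U)\,\partial^\nu U\cdot\partial_\nu U+\tfrac12(\partial_l\widetilde G_V)\,\partial^\nu V\cdot\partial_\nu V-S\cdot\partial_l\widetilde B .
\]
After multiplication by the invertible matrix $(\partial_\mu X^l)$, it becomes the second identity of \eqref{bal}.
\end{proof}

\section{Uniform bounds on the cascade}\label{sec:3}
Let $K\subset Q_0=[0,1]^N$ be compact and nonempty. A cube of level $n$ is a set $Q=2^{-n}(\mathbf i+Q_0)\subset Q_0$ with $\mathbf i\in\mathbb Z^N$. We denote by $c_Q$ its center and, if $n\ge1$, by $\widehat Q$ the cube of level $n-1$ which contains it. Set
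\[
t_n=\sqrt N\,2^{-n-1},\qquad z_Q=(-t_n,c_Q),\qquad T=2\sqrt N .
\]
Since $|c_Q-c_{\widehat Q}|=t_n=t_{n-1}-t_n$, the vector $z_Q-z_{\widehat Q}$ is null and future directed.

Let $s$ be the least integer with $(4/3)^s\ge2^{N+1}$. For $M_0$ large, let
\[
M_j=M_0^{(4/3)^j},\qquad A_j=M_j^{25/24},\qquad\text{so that}\quad A_{j+1}=M_j^{25/18}.
\]
An \emph{event} is a pair $e=(Q,i)$, where $Q$ is a cube of level $n\ge1$ which meets $K$, and $0\le i<s$. Its \emph{rank} is $j=s(n-1)+i$. If $i<s-1$, its only child is $(Q,i+1)$. The children of $(Q,s-1)$ are the events $(Q',0)$ with $\widehat{Q'}=Q$. The events of rank $0$ are called roots, and any other event $e$ has a parent $e^-$.

\begin{lem}\label{le:frames}
For $M_0$ large, one can attach to each event $e=(Q,i)$ of rank $j$ a number $R_e\in[M_j^{1/20},M_j^{4/9}]$, a rotation $\Rot_e$ and an affine map $\Fr_e$, independent of $K$, with the following properties. Let $\LL_e$ be the map $\LL$ with parameters $(M_j,R_e)$. Then
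\[
\Fr_e(z)=z_{Q_0}+M_0^{-3/4}\Rot_ez\ \text{ if $e$ is a root},\qquad\Fr_e=\Fr_{e^-}\circ\LL_{e^-}^{-1}\circ\Rot_e\ \text{ otherwise}.
\]
The point $\Fr_e(0)$ lies on the segment $[z_{\widehat Q},z_Q]$ and equals $z_{\widehat Q}$ if $i=0$. Moreover,
\begin{equation}\label{frames}
\|d\Fr_e\|\le M_j^{-1/12},\qquad\|d\Fr_e^{-1}\|\le M_j^3 .
\end{equation}
\end{lem}
\begin{proof}
The linear part of $\LL^{-1}$ is diagonal in an orthonormal basis, and its entries $1/M$, $R^2/M$, $R/M$ lie in $[M^{-1},M^{-1/9}]$. Since $M_{j-1}^{1/9}=M_j^{1/12}$ and $\prod_{-1\le l<j}M_l\le M_j^3$, the bounds \eqref{frames} hold for any admissible choice of the $R_e$.

We argue by induction on the level $n$. Let $e=(Q,0)$ have rank $j$. The map $\Fr_e$ is known up to the rotation $\Rot_e$, and $\Fr_e(0)=z_{\widehat Q}$. It preserves future directed null vectors. So we can choose $\Rot_e$ such that $\Fr_e^{-1}(z_Q)$ is the point $(t,x_1,y)=(\delta,\delta,0)$ with $\delta>0$. By \eqref{frames},
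\[
t_nM_j^{1/12}\le\delta\le t_nM_j^3 .
\]
Take $\Rot_{(Q,i)}=\mathrm{Id}$ for $i\ge1$, and $R_{(Q,i)}=M_{j+i}^\theta$ for $0\le i<s$, where $\frac1{20}\le\theta\le\frac49$. In the coordinates of $e$, the origins of $(Q,1),\dots,(Q,s-1)$, and then the common origin of the children of $(Q,s-1)$, lie in this order on the ray $\{t=x_1>0,\ y=0\}$. The last of these points has time coordinate
\[
\sum_{i<s}M_{j+i}^\theta\prod_{l<i}M_{j+l}^{2\theta-1}=\sum_{i<s}M_j^{(7\theta-3)(4/3)^i+3-6\theta}.
\]
For $\theta=\frac1{20}$, this is at most $sM_j^{1/20}<\delta$. For $\theta=\frac49$, it is at least $M_j^{10}>\delta$, because $(4/3)^{s-1}\ge96$. Hence it equals $\delta$ for some $\theta$.
\end{proof}

The map $\Fr_e$ multiplies $\eta$ by a constant $\lambda_e^2$, with $M_j^{-3}\le\lambda_e\le1$. We set $\Omega_e=\Fr_e(\Omega)$, where $\Omega$ is defined with $R=R_e$, and
\[
\Ter_Q=\{-5t_n\le t\le-t_n/2,\ |x-c_Q|\le4t_n\}.
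\]
By \eqref{frames}, the diameters of $\Omega_e$ and $\Omega_{e^-}$ are much smaller than $t_n$. Hence both sets are contained in $\Ter_Q$.

We now describe the components of $u$. The \emph{color} of $e=(Q,i)$ is the pair made of its rank modulo $6s$ and of the index $\mathbf i$ of $Q$ modulo $10N$. The target has coordinates $(Z,\ell)\in\R^{N+1}\times\R$ and, for each color, a block of coordinates
\[
(Y,X,U,V)\in\R\times\R^{N+1}\times\R^{m_0}\times\R^{m_0}.
\]
This defines $m$, which depends only on $N$. The block of an event is the block of its color. An event and its children have pairwise distinct blocks, and so do the roots. To an event $e$ of rank $j$ we associate the profile
\[
\mathbf W_e=\big(W^*,\ W_{\Xi\circ\Rot_e^{-1}},\ A_jW_{\Pi\circ\Rot_e^{-1}},\ A_jW_{\Pi\circ\Rot_e^{-1}}\big)
\]
and the free wave $w_e=\mathbf W_e\circ\Rot_e\circ\Fr_e^{-1}$. Note that $w_e\circ\Fr_{e^-}=\mathbf W_e\circ\LL_{e^-}$, so that its components have the form required in Lemma~\ref{le:beam}.

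Enumerate all the cubes of positive level as $Q_1,Q_2,\dots$, by increasing level, and let
\[
\ell(K)=2\sum_{Q_i\cap K\ne\emptyset}3^{-i}\in[0,1].
\]
Let $u_{-1}$ be the free wave with the following Cauchy data at $t=-T$:
\begin{itemize}
\item for $(Z,\ell)$, those of $(z,\ell(K))$, multiplied by $\chi(|x|/(15\sqrt N))$;
\item for the block of a root $e$, those of $w_e$, multiplied by $\chi(|x|/(5\sqrt N))$;
\item zero for the other blocks.
\end{itemize}
By finite speed of propagation, the block of a root $e$ equals $w_e$ on all the sets $\Ter_Q$.

Assume that $u_{j-1}$ is defined. For each event $e$ of rank $j$, we apply Proposition~\ref{pr:step} with $(M,R)=(M_j,R_e)$. The fields $(X_0,U,V_0)$ are taken from the block of $e$ in $u_{j-1}\circ\Fr_e$, and $B_0$ consists of the full blocks of the children of $e$. The source $S$ is given by Lemma~\ref{le:beam} for the profiles of these children. We obtain a tensor $\gamma_e$ and a source $f$, which we extend by zero to the other components. We set $f_e=\lambda_e^{-2}f\circ\Fr_e^{-1}$, and we define $u_j$ by adding to $u_{j-1}$ the retarded solutions with the sources $f_e$.

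\begin{prop}\label{pr:cascade}
For $M_0$ large, independently of $K$, this construction can be carried out for all $j$ with a fixed sequence $(\Gamma_k)$. The limit $u=\lim u_j$ is smooth on $[-T,0)\times\R^N$, and for every event $e=(Q,i)$,
\begin{equation}\label{local}
\EE_{\gamma_e}(u)=f_e\ \text{ on }\Omega_e,\qquad\gamma_e=0\ \text{ near }u(z)\ \text{ if }z\in\Omega_e\setminus\Fr_e(\Omega_0).
\end{equation}
Moreover, the component $Y$ of the block of $e$ satisfies
\begin{equation}\label{switch}
|Y-1|<\tfrac14\ \text{ on }\Fr_e(\Omega_0),\qquad|Y|<\tfrac12\ \text{ on }\Ter_Q\setminus\Omega_e .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1.} Separation of the events. Let $v_e$ be the sum of the wave emitted into the block of $e$ by its parent (or of the initial wave, for a root), and of the wave generated in this block by $f_e$. Each block of $u$ is the sum of the $v_e$ over the events of the corresponding color, and the source of $v_e$ is supported in $\Ter_Q$.

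Let $e=(Q,i)$ and $e'=(Q',i')$ be distinct events of the same color, with ranks $j\le j'$ and levels $n\le n'$. If $j=j'$, then $|c_Q-c_{Q'}|\ge20t_n$, so that $\Ter_Q$ and $\Ter_{Q'}$ are causally unrelated. Otherwise $j'\ge j+6s$ and $n'\ge n+5$, so that $\Ter_{Q'}$ is later than $\Ter_Q$, with a time gap at least $t_n/4$. Therefore, on $\Ter_Q$, the block of $e$ equals $v_e+o_e$, where $o_e$ is the sum of the $v_{e''}$ of the same color and of rank at most $j-6s$. The function $o_e$ is a free wave on $\Ter_Q$.

In the coordinates of $e^-$, the set $\Omega_e$ is contained in $\{t>R_{e^-}/2\}$, whereas $\Omega\subset\{t\le r_3\}$. Hence $f_e$ has no influence on $\Omega_{e^-}$, and the cut-off $\chi_0$ used by the parent equals $1$ on $\Omega_e$. So the incoming fields of $e$ are free waves on $\Omega_e$, and the only later modification of these fields on $\Omega_e$ is the one caused by $f_e$. Thus \eqref{local} follows from Proposition~\ref{pr:step}(i), once we know that the construction does not stop.

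\textbf{Step 2.} A rough bound. Assume that the construction has been carried out up to rank $j$. Let $\mathcal N_j^k$ be the sum of the $H^{k+1}((-T,0)\times\R^N)$ norms of the blocks of $u_{-1}$ and of all the retarded solutions of rank at most $j$. We have $\mathcal N_{-1}^k\le C_kM_0^{k+2}$. By Proposition~\ref{pr:step}(iii) and \eqref{frames}, an event of rank $j$ satisfies
\[
\|f_e\|_{H^k}\le C_kM_j^{3k+6}\big(M_j^{k+2}+\mathcal N_{j-1}^k\big).
\]
There are at most $2^{Nn}\le M_j$ such events. The energy inequality gives
\[
1+\mathcal N_j^k\le C_kM_j^{4k+9}(1+\mathcal N_{j-1}^k).
\]
Observe that no derivative is lost. Since $\prod_{0\le l\le j}M_l\le M_j^4$ and $\sup_jC_k^j/M_j<\infty$, we obtain
\[
\mathcal N_j^k\le C_kM_j^{17k+39},
\]
with new constants, which do not depend on $(\Gamma_k)$.

\textbf{Step 3.} Control of the incoming fields. Let $e$ have rank $j$, and let $o$ be either $o_e$ or $o_{e'}$ for a child $e'$ of $e$. The function $o$ is made of waves of rank at most $j+1-6s$. By Step 2, Sobolev's embedding and \eqref{frames}, for $|\beta|\ge1$,
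\[
|\partial^\beta(o\circ\Fr_e)|\le C_\beta\big(M_{j+1-6s}^{17N+56}M_j^{-1/12}\big)^{|\beta|}\le C_\beta M_j^{-1/24}\quad\text{on }\Omega .
\]
We used here $(4/3)^{6s-1}\ge2^{6N+5}\ge24(17N+56)$.

By Step 1 and \eqref{err}, the block of $e$ in $u_{j-1}\circ\Fr_e$ equals $\mathbf W_e\circ\Rot_e+o_e\circ\Fr_e$ on $\Omega$, up to an error whose derivatives are $O(M_{j-1}^{-1})$. The blocks of the children are the functions $o_{e'}\circ\Fr_e$. Hence \eqref{H2} holds with a sequence $(\Gamma_k)$ depending only on $N$. By \eqref{WP}, \eqref{H1} holds if $M_0$ is large. Taking $M_0$ above the threshold of Proposition~\ref{pr:step} for this sequence, we close the induction. Only finitely many events occur before any negative time, so $u$ is smooth for $t<0$.

\textbf{Step 4.} Proof of \eqref{switch}. The source $f_e$ does not act on the component $Y$ of the block of $e$. So, on $\Ter_Q$, the component $Y$ of $v_e$ equals
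\[
\chi_e\,W^*\circ\Rot_e\circ\Fr_e^{-1}+O(M_{j-1}^{-1}),
\]
where $0\le\chi_e\le1$ and $\chi_e=1$ on $\Omega_e$. The same formula holds on $\Ter_Q$ for each event $e''$ which contributes to $o_e$. If $e''$ has rank $j''$ and level $n''$, then $|\Fr_{e''}^{-1}(z)|\ge\frac14t_{n''}M_{j''}^{1/12}$ on $\Ter_Q$, by Step 1 and \eqref{frames}. By the decay of $W^*$, the component $Y$ of $o_e$ is bounded by
\[
C\sum_{j''\ge0}2^{(N+1)n''}M_{j''}^{-1/12},
\]
which tends to $0$ as $M_0\to\infty$. We conclude by \eqref{Wstar}.
\end{proof}

\section{End of the proof of Theorem~\ref{TH:1}}\label{sec:4}
Equation \eqref{wm} is invariant under translations and dilations, so it suffices to treat the sets $K\subset Q_0$.

We first define the metric. The \emph{$n$-pattern} of $K$ is the set of the cubes of level at most $n+1$ which meet $K$. The construction for the events of level at most $n$ uses only this pattern. We make the choices in Proposition~\ref{pr:step} once for each pattern, so that $\gamma_e$ depends only on $e$ and on the $n$-pattern $\mathfrak p$, where $n$ is the level of $e$. We write it $\gamma_{e,\mathfrak p}$.

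An $n$-pattern is determined by the first $I_n\le2^{N(n+2)}$ ternary digits of $\ell(K)$. Hence there are cut-offs $\chi_{\mathfrak p}(\ell)$, with disjoint supports for each fixed $n$, such that $\chi_{\mathfrak p}=1$ near $\ell(K)$ when $K$ has the pattern $\mathfrak p$, and $\|\chi_{\mathfrak p}\|_{\mathcal C^k}\le C_k3^{kI_n}$. Let $\chi_Q(Z)$ be a cut-off supported in $\Ter_Q$ and equal to $1$ near $\Omega_e$ for all the events $e=(Q,i)$, with $\|\chi_Q\|_{\mathcal C^k}\le C_k2^{kn}$. Finally, let $\chi^*(Y)=\chi(4(Y-1))$. We extend these functions periodically, and we define $g$ as the flat metric plus
\begin{equation}\label{metric}
\gamma=\sum_{n\ge1}\ \sum_{\mathfrak p}\ \sum_{e=(Q,i)}\chi_{\mathfrak p}(\ell)\,\chi_Q(Z)\,\chi^*(Y_e)\,\gamma_{e,\mathfrak p}.
\end{equation}
Here $\mathfrak p$ runs over the $n$-patterns, $e$ runs over the events of level $n$ of $\mathfrak p$, and $Y_e$ is the coordinate $Y$ of the block of $e$. This tensor does not depend on $K$.

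By Proposition~\ref{pr:step}(ii), the terms of level $n$ have a total $\mathcal C^k$ norm at most
\[
C_k\,2^{Nn}\big(2^n3^{I_n}\big)^kM_{s(n-1)}^{-1/13}.
\]
Since $\log M_{s(n-1)}\ge2^{(N+1)(n-1)}\log M_0$, the series \eqref{metric} converges in every $\mathcal C^k$, and its sum tends to $0$ in $\mathcal C^\infty$ as $M_0\to\infty$. Thus $g$ is a smooth Riemannian metric in the prescribed neighborhood of the flat one.

Next, we check that the map $u$ associated with $K$ solves \eqref{wm}. By construction $\Box u=\sum_ef_e$, so we must show that $\EE_\gamma(u)=\sum_ef_e$. Fix $z=(t,x)$ with $-T\le t<0$, and consider one term of \eqref{metric}.

If $|x|>12\sqrt N$, all the blocks vanish near $z$, and the term vanishes near $u(z)$ because of the factor $\chi^*$. Otherwise, $(Z,\ell)=(z,\ell(K))$. The term then vanishes near $u(z)$ unless $\mathfrak p$ is the $n$-pattern of $K$ and $z\in\Ter_Q$. In that case, by \eqref{switch} and \eqref{local}, it still vanishes near $u(z)$ unless $z\in\Fr_e(\Omega_0)$. For such a point, the three cut-offs equal $1$ near $u(z)$, and the contribution of the term to \eqref{def:E} is $f_e(z)$, by \eqref{local}. Since $f_e$ is supported in $\Fr_e(\Omega_0)$, the claim follows. Moreover, $u=0$ for $|x|\ge32\sqrt N$.

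Let $x_0\notin K$. The sources of level $n$ are supported in $\{t\ge-5t_n\}$, at distance at most $5t_n$ from $K$. For $t\le0$, the waves which they generate are supported at distance at most $10t_n$ from $K$. Hence, near $x_0$, the map $u$ is a finite sum of functions which are smooth up to $t=0$.

Let $x_0\in K$, and let $Q$ be a cube of level $n$ containing $x_0$, so that $|c_Q-x_0|\le t_n$. The point $z_Q$ is the origin of an event $e$ of rank $sn$. By \eqref{H1}, the component $U^1$ of its block satisfies, at this point,
\[
|\nabla U^1|^2\ge\partial^\mu U^1\partial_\mu U^1\ge\tfrac12\lambda_e^{-2}A_{sn}^2 .
\]
Thus $|\nabla u(-t_n,c_Q)|\ge A_{sn}/2$, which grows faster than any power of $1/t_n$. This proves \eqref{xK}, in the stronger form stated in Remark~\ref{rk:1}.

It remains to prove the convergence stated in that remark. For an event $e$ of rank $j$, we have $\lambda_e\le\prod_{0\le l<j}M_l^{-5/9}=(M_j/M_0)^{-5/3}$. By Proposition~\ref{pr:step}(ii) and $N\ge6$,
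\[
\|f_e\|_{L^2(\R^{1+N})}\le C\lambda_e^{\frac{N-3}2}M_j^2\le CM_0^{5/2}M_j^{-1/2}.
\]
The sum over all the events is finite. Hence $\Box u\in L^1((-T,0);L^2(\R^N))$, and the energy inequality shows that $(u,\partial_tu)\in\mathcal C([-T,0];H^1\times L^2)$. \qed

\end{document}
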